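\documentclass[reqno, 12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\K{\mathbb{K}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\M{\mathcal{M}}
\def\R{\mathcal{R}}
\def\T{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Polynomial-time factorization of linear operators]
{Polynomial-time factorization of linear \\ differential and recurrence operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a deterministic algorithm that factors a linear differential operator with coefficients in $\Qbar(z)$ in time polynomial in the bit size of the operator and in the degree of the factors. The best previous bound, due to Grigoriev, is exponential in the order. The algorithm also applies to linear recurrence and $q$-difference operators. In the opposite direction, we prove that finding the least degree of a proper right factor is NP-hard, and that deciding reducibility in the Weyl algebra $\Q[z][\frac{d}{dz}]$ is NP-complete.
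\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\em Context}
Let $\K\subset\Qbar\subset\mathbb C$ be a number field, let $\partial=\frac{d}{dz}$, and consider an operator
\begin{equation}\label{eq:L}
L=\sum_{j=0}^m p_j(z)\,\partial^j,\qquad p_j\in\K[z],\quad \deg(p_j)\le q,\quad p_m\ne0,\quad m\ge1 .
\end{equation}
The \emph{size} of $L$ is the number of bits in its dense representation, including a defining polynomial for~$\K$. The \emph{degree} $\deg_z(M)$ of a monic operator $M\in\Qbar(z)[\partial]$ is the largest degree of its coefficients after multiplication by their least common denominator. A right factor of $L$ is \emph{proper} if its order is neither $0$ nor~$m$. A \emph{complete factorization} of $L$ is an identity $L=p_mF_\ell\cdots F_1$ with $F_1,\dots,F_\ell$ monic and irreducible in $\Qbar(z)[\partial]$.

Polynomials over $\Q$ can be factored in polynomial time~\cite{LLL82}. For differential operators, two obstacles have stood in the way of such a result. The first one cannot be removed: the degree of a factor may be exponential in the size of~$L$. It is however well understood, since Bostan, Rivoal and Salvy~\cite{BRS21} have bounded this degree by a polynomial in $m$, $q$ and the local exponents. The second obstacle is that the known algorithms have no polynomial bound even when the factors are small. They rely on exterior powers of $L$, on a search through combinations of local data, or on numerical computations at a precision that has not been bounded. According to the recent accounts in~\cite{BRS24,CGM22}, the only worst-case estimate is that of Grigoriev~\cite{Grigoriev90}. It reads
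\begin{equation}\label{eq:grig}
\big(N\cdot\operatorname{size}(L)\big)^{O(m^4)},
\end{equation}
where $N$ bounds the degrees of all the factors in all the factorizations of~$L$. Our purpose is to remove the second obstacle.

\medskip

\paragraph{\em Main result}
The output has to be specified with some care. Already for an operator with constant coefficients, the coefficients of a complete factorization may generate a field of degree~$m!$. As is usual for the absolute factorization of polynomials, we therefore return only one member of each family of conjugate factors. A \emph{decomposition} of $L$ consists of
\begin{itemize}
\item[$\bullet$] a factorization $L=p_mL_s\cdots L_1$ into monic operators $L_i\in\K(z)[\partial]$ of positive order;
\item[$\bullet$] for each $i$, an extension $\K_i/\K$ of degree at most the order of $L_i$, and a monic operator $R_i\in\K_i(z)[\partial]$ such that $L_i$ is the least common left multiple (lclm) of the conjugates of $R_i$ over~$\K$.
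\end{itemize}
It is \emph{complete} if every $R_i$ is irreducible in $\Qbar(z)[\partial]$. A complete factorization is then obtained by including the conjugates of $R_i$ in the lclm one at a time, since each of them contributes either nothing or one irreducible left factor.

\begin{theorem}\label{theo:main}
There is a deterministic algorithm that takes as input $L$ and an integer $D\ge1$, and computes a decomposition of $L$ with the following properties, in a number of bit operations polynomial in $\operatorname{size}(L)$ and~$D$.
\begin{itemize}
\item[(i)] If $L$ has a proper monic right factor of degree at most $D$ in $\Qbar(z)[\partial]$, then $R_1$ is a proper right factor of~$L$.
\item[(ii)] If $L$ has a complete factorization in which all the $F_i$, or all the products $F_i\cdots F_1$, have degree at most~$D$, then the decomposition is complete.
\end{itemize}
Within the same time, the algorithm computes, up to conjugation, a list of first-order right factors of $L$ whose solutions span a space containing the solutions of all the first-order right factors of degree at most~$D$.
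\end{theorem}

Thus the exponent $O(m^4)$ in~\eqref{eq:grig} is replaced by an absolute constant, independent of $\K$ as well. Moreover, $N$ is replaced by the degree of the best complete factorization instead of the worst one. No assumption is made on the singularities of~$L$. The last assertion gives the hyperexponential solutions of degree at most $D$ in polynomial time.

\medskip

\paragraph{\em Factoring without a given degree bound}
Let $E$ be the largest modulus of the generalized exponents of $L$ at its finite singularities and at infinity. By~\cite[Theorem~1]{BRS21}, every monic right factor $M$ of $L$ satisfies
\begin{equation}\label{eq:BRS}
\deg_z(M)\le m^2(q+1)E+m^3(q+1)(m+q+1).
\end{equation}

\begin{corollary}\label{coro}
{\rm (a)} If $L$ is reducible in $\Qbar(z)[\partial]$, a proper right factor can be found in time polynomial in $\operatorname{size}(L)$ and in the least degree of a proper monic right factor. This degree need not be known.

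{\rm (b)} Given $L$ and an integer $E'\ge E$, one can compute a complete decomposition of $L$, and in particular decide its irreducibility, in time polynomial in $\operatorname{size}(L)$ and~$E'$.

{\rm (c)} If $L$ is Fuchsian, the same can be done from $L$ alone, in time polynomial in $\operatorname{size}(L)$ and~$E$.
\end{corollary}

\begin{proof}
For (a), apply Theorem~\ref{theo:main} with $D=1,2,4,\dots$ until $R_1$ is proper. For (b), take $D$ from~\eqref{eq:BRS}. For (c), compute the indicial polynomials of $L$ and approximate their roots, which takes polynomial time, then use~(b).
\end{proof}

In particular, Fuchsian operators with polynomially bounded exponents are factored in time polynomial in their size.

\medskip

\paragraph{\em Recurrence operators}
Our algorithm makes no use of the singularities of $L$, and this allows it to cover other types of equations.

\begin{theorem}\label{theo:rec}
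Let $\sigma$ be the automorphism $z\mapsto z+1$ of $\Qbar(z)$, or the automorphism $z\mapsto\tau z$, where $\tau\in\K^*$ is part of the input and is not a root of unity. Theorem~\ref{theo:main} also holds for the operators~\eqref{eq:L} with $p_0\neq0$ in the ring $\Qbar(z)[\partial]$ defined by the rule $\partial f=\sigma(f)\partial$.
\end{theorem}

In particular, the hypergeometric solutions of a linear recurrence whose ratio of consecutive terms has degree at most $D$ can be found in time polynomial in $D$ and in the size of the recurrence. The algorithms of Petkov\v sek~\cite{Petkovsek92} and van Hoeij~\cite{Hoeij99}, and their extension to systems~\cite{BHMZ24}, run through a set of candidates that may be exponentially large. The general factorization algorithm of~\cite{BrPe96} also requires exterior powers.

\medskip

\paragraph{\em Optimality of Theorem~\ref{theo:main}}
The running time has to depend on~$D$. For $k\ge1$, the Kummer operator $z\partial^2+(2-z)\partial+k$ considered in~\cite{BRS21} has size $O(\log k)$, and its only proper monic right factor has degree~$k$.

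The factor $R_1$ in~(i) has polynomially bounded degree, but this degree may exceed~$D$. One may also wish for factors with polynomial coefficients, for which the first obstacle above disappears, since their degree is at most~$q$. Both refinements are impossible in polynomial time unless $\mathrm{P}=\mathrm{NP}$.

\begin{theorem}\label{theo:hard}
Let the input be an operator $L\in\Z[z][\frac{d}{dz}]$ in dense representation.
\begin{itemize}
\item[(i)] It is NP-hard to decide whether $L$ has a proper monic right factor of degree at most $D$ in $\Qbar(z)[\frac{d}{dz}]$, even if $D$ is written in unary.
\item[(ii)] It is NP-complete to decide whether $L$ is a product of two non-constant elements of the Weyl algebra $\Q[z][\frac{d}{dz}]$. The same problem for $\Qbar[z][\frac{d}{dz}]$ is NP-hard.
\end{itemize}
\end{theorem}

Two questions are not settled here. We do not know whether irreducibility in $\Qbar(z)[\partial]$ can be decided in time polynomial in $\operatorname{size}(L)$ alone. Also, our factors are irreducible over $\Qbar(z)$, as in~\cite{Grigoriev90}, and we do not claim that the $L_i$ are irreducible over~$\K(z)$.

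\medskip

\paragraph{\em Related works}
The classical method, usually named after Beke~\cite{Beke1894}, reduces factorization to the search for hyperexponential solutions of exterior powers; its history is told in~\cite{BRS24}. Singer's eigenring method~\cite{Singer96} and van Hoeij's local-to-global method~\cite{Hoeij97} are much faster in practice, but fall back on exterior powers in hard cases. For first-order factors, Johansson, Kauers and Mezzarobba~\cite{JKM13} avoid the combinatorial search by numerical evaluation, without claiming polynomial time. The Weyl algebra is known to have the finite factorization property~\cite{Tsarev96,BHL17}; we are not aware of an earlier hardness result for it.

Right factors correspond to the subspaces of solutions that are stable under the differential Galois group. Van der Hoeven~\cite{Hoeven07}, and then Chyzak, Goyer and Mezzarobba~\cite{CGM22}, search for these subspaces using numerical approximations of generators of the group. We also reduce the problem to the stable subspaces of a matrix algebra, but our algebra is defined over $\K$ and is computed exactly. It comes from the linear relations of degree at most $D$ between the entries of a fundamental matrix. The idea of recovering such relations from truncated series is that of Hrushovski's algorithm for the Galois group~\cite{Hrushovski02,Feng15}. The new point is Proposition~\ref{prop:algebra}: for \emph{every} $D$, the resulting algebra detects all the factors of degree at most~$D$, and all its stable subspaces come from true factors of polynomially bounded degree.

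Two auxiliary tools are essentially known, and are proved below in the form that we need. Lemma~\ref{lem:zero} is an easy case of the multiplicity estimates of Shidlovskii~\cite{Shidlovskii89} and Bertrand and Beukers~\cite{BeBe85}. Lemma~\ref{lem:modules} follows the work of Friedl and R\'onyai~\cite{FrRo85}, Eberly~\cite{Eberly91}, and de Graaf and Ivanyos~\cite{GrIv00} on matrix algebras.

\section{Proof of Theorem~\ref{theo:main}}\label{sec:main}

We write $C=\Qbar$, $F=C(z)$ and $\D=F[\partial]$. If $U$ is a space of constant columns, $U^\perp$ is the space of constant rows that annihilate it, and conversely. We use freely that linear algebra over a number field $\K'$ and over $\K'(z)$ takes polynomial time, and that the same holds for the factorization of polynomials in $\K'[z]$~\cite{Lenstra83,Landau85}. The exact division of two operators is a linear system over $\K'(z)$ of polynomial size.

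After translating $z$ by an integer between $0$ and $q$, which does not change any degree, we assume that $p_m(0)\ne0$.

\subsection{Two lemmas on first-order systems}\label{ssec:systems}
Consider a system
\begin{equation}\label{eq:sys}
\partial y=Ay,\qquad A=B/b,\qquad B\in M_n(C[z]),\quad b\in C[z],\quad b(0)\neq0,
\end{equation}
where $B$ and $b$ have degree at most~$q$. Let $Y\in GL_n(C[[z]])$ be its fundamental matrix with $Y(0)=I$, and let $\Omega=C((z))$. For a row $\varphi\in F^n$, set $\Delta\varphi=\varphi'+\varphi A$, so that $\partial(\varphi Y)=(\Delta\varphi)Y$. A \emph{submodule} is an $F$-subspace $\M$ of rows that is stable under~$\Delta$.

The polynomial rows of a submodule $\M$ form a direct summand of $C[z]^n$. We denote by $W$ a matrix whose rows are a $C[z]$-basis of this summand. It has full row rank at every point of~$C$. Hence the space $\M(0)$ of values at $0$ of the polynomial rows of $\M$, which is the row space of $W(0)$, satisfies $\dim_C\M(0)=\dim_F\M$.

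\begin{lemma}\label{lem:fiber}
Let $\M$ be a submodule and let $v\in C^n$ be a column. Then $\varphi Yv=0$ for all $\varphi\in\M$ if and only if $v\in\M(0)^\perp$. Moreover, the spans over $\Omega$ satisfy
\begin{equation}\label{eq:span}
\Omega\M=\Omega\M(0)\,Y^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The rows of $b\Delta W$ are polynomial and belong to $\M$, so $b\Delta W=GW$ for a polynomial matrix~$G$. The column $u=WYv$ therefore satisfies $b\,\partial u=Gu$. As $b(0)\neq0$, it is zero if and only if $u(0)=W(0)v$ is zero. This is the first assertion. It shows that the rows of $WY$ annihilate $\M(0)^\perp$, whence $\Omega\M Y\subset\Omega\M(0)$. These two spaces have the same dimension.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $\varphi\neq0$ be a polynomial row of degree at most~$d$. The submodule generated by $\varphi$ is spanned by polynomial rows of degree at most $d+(n-1)q$. For $v\in C^n$, we have $\varphi Yv=0$ if and only if the first
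\[
T=n(d+1)+\tfrac12\,n(n-1)q
\]
coefficients of $\varphi Yv$ vanish.
\end{lemma}

\begin{proof}
Set $\varphi_0=\varphi$ and $\varphi_{j+1}=b\Delta\varphi_j$. The row $\varphi_j$ is polynomial of degree at most $d+jq$. Let $\rho\le n$ be the least index such that $\varphi_\rho$ is an $F$-linear combination of the previous rows. Then $\varphi_0,\dots,\varphi_{\rho-1}$ is a basis of the submodule $\M$ generated by $\varphi$, which proves the first assertion.

The matrix with rows $\varphi_0,\dots,\varphi_{\rho-1}$ is $HW$ for a square polynomial matrix~$H$. The determinant of $H$ is non-zero and divides every maximal minor of $HW$, so that
\begin{equation}\label{eq:detH}
\deg(\det H)\le\rho d+\tfrac12\,\rho(\rho-1)q\le T-\rho .
\end{equation}
Suppose that the first $T$ coefficients of $\varphi Yv$ vanish, and let $u=WYv$. Since $\varphi_{j+1}Yv=b\,\partial(\varphi_jYv)$, the first $T-j$ coefficients of $\varphi_jYv$ vanish. Hence the first $T-\rho+1$ coefficients of $Hu$ vanish, and so do those of $(\det H)u$. By~\eqref{eq:detH}, this forces $u(0)=0$, and Lemma~\ref{lem:fiber} gives $\varphi Yv=0$.
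\end{proof}

\subsection{An algebra that detects the factors of small degree}\label{ssec:algebra}
From now on, $A$ is the companion matrix of $L$, with $n=m$ and $b=p_m$. For $v\in C^m$, let $y_v$ be the first entry of~$Yv$. The map $v\mapsto y_v$ identifies $C^m$ with the space of solutions of~$L$. We identify a row $\varphi=(b_0,\dots,b_{m-1})$ with the operator $\sum b_j\partial^j$. Then $\varphi(y_v)=\varphi Yv$, and $\Delta$ is the left multiplication by $\partial$ on $F^m=\D/\D L$.

To a monic right factor $M$ of $L$ of order $r$, we attach the space
\[
U_M=\{v\in C^m:\ M(y_v)=0\}.
\]
The submodule $\M=\D M/\D L$ has dimension $m-r$. By Lemma~\ref{lem:fiber}, $U_M=\M(0)^\perp$, so that $\dim U_M=r$. We shall use the standard fact:
\begin{itemize}
\item[$(*)$] a non-zero operator of order less than $r$ cannot have $r$ linearly independent solutions.
\end{itemize}
Together with Euclidean division, it shows that an operator is a left multiple of $M$ if and only if it annihilates $y_v$ for all $v\in U_M$. Thus the map $M\mapsto U_M$ is injective, and $M$ is a right factor of $M'$ if and only if $U_M\subset U_{M'}$. This map commutes with the action of $\operatorname{Gal}(C/\K)$.

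\begin{proposition}\label{prop:algebra}
In time polynomial in $\operatorname{size}(L)$ and $D$, one can compute matrices in $M_m(\K)$ forming a basis of a unital subalgebra $\A\subset M_m(C)$ with the following properties.
\begin{itemize}
\item[(a)] If $M$ is a monic right factor of $L$ with $\deg_z(M)\le D$, then $U_M$ is stable under~$\A$.
\item[(b)] If a subspace $U\subset C^m$ is stable under $\A$, then $U=U_M$ for a monic right factor $M$ of $L$, and
\[
\deg_z(M)\le m^3(D+m^2q).
\]
\end{itemize}
In {\rm(b)}, given a basis of $U$ over an extension $\K'$ of $\K$, the operator $M\in\K'(z)[\partial]$ can be computed in time polynomial in $\operatorname{size}(L)$, $D$ and the size of this basis and of~$\K'$.
\end{proposition}

\begin{proof}
\emph{Construction of $\A$.} The equation $\partial X=AX$ for an $m\times m$ matrix $X$ is a system of type~\eqref{eq:sys}, of dimension $m^2$ and with the same $b$ and~$q$. Its solutions are the $YX_0$ with $X_0\in M_m(C)$. We write the linear forms in $X$ as $\tr(PX)$ with $P\in M_m(F)$. Then $\Delta$ acts on $P$ row by row, and~\eqref{eq:span} holds as written for the submodules of~$M_m(F)$. Define
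\begin{align*}
\R&=\{P\in M_m(C[z]):\ \deg(P)\le D,\ \tr(PY)=0\},\\
\mathcal B&=\{X\in M_m(C):\ \tr(P(0)X)=0\text{ for all }P\in\R\},
\end{align*}
and let $\A$ be the unital algebra generated by~$\mathcal B$.

By Lemma~\ref{lem:zero}, $\R$ is defined by $O(m^2D+m^4q)$ linear equations over $\K$, which involve as many Taylor coefficients of~$Y$. These coefficients have polynomial size and are computed in polynomial time, since $b^k\partial^kY=B_kY$ with $B_0=I$ and $B_{k+1}=bB_k'-kb'B_k+B_kB$. We deduce bases of $\R$ and $\mathcal B$ over $\K$. A basis of $\A$ is then obtained by multiplying by the basis elements of $\mathcal B$ until the span stops growing. It consists of products of fewer than $m^2$ of these elements, so it has polynomial size.

A subspace $U$ is stable under $\A$ if and only if $wXv=\tr(vwX)$ vanishes for all $X\in\mathcal B$, $v\in U$ and $w\in U^\perp$. Let $\R(0)=\{P(0):P\in\R\}$. The trace form being non-degenerate on $M_m(C)$, we obtain
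\begin{equation}\label{eq:crit}
U\text{ is stable under }\A\iff vw\in\R(0)\text{ for all }v\in U\text{ and }w\in U^\perp .
\end{equation}

\smallskip

\emph{Proof of {\rm(a)}.} Let $r$ be the order of $M$, and let $\widetilde M$ be a multiple of $M$ by a non-zero polynomial, with polynomial coefficients of degree at most~$D$. The operators $\partial^j\widetilde M$ for $0\le j<m-r$ form a basis of $\M=\D M/\D L$ made of polynomial rows of degree at most~$D$. If their values at $0$ are dependent, some non-trivial constant linear combination vanishes at~$0$. We divide this combination by $z$ and substitute it for one of the rows that occur in it. The degrees remain at most $D$, and the valuation at $0$ of a fixed non-zero maximal minor decreases by one. After finitely many such steps, the values at $0$ are independent, so they span $\M(0)=U_M^\perp$.

Consequently, every $w\in U_M^\perp$ is equal to $\varphi(0)$ for some polynomial row $\varphi\in\M$ of degree at most~$D$. For $v\in U_M$, the matrix $P=v\varphi$ satisfies $\tr(PY)=\varphi Yv=0$. Hence $P\in\R$ and $P(0)=vw$, and we conclude by~\eqref{eq:crit}.

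\smallskip

\emph{Proof of {\rm(b)}.} Let $v_1,\dots,v_r$ be a basis of $U$. We may assume that $0<r<m$. Let $\T\subset M_m(F)$ be the submodule generated by~$\R$. Since $\tr((\Delta P)Y)=\partial\tr(PY)$, we have
\begin{equation}\label{eq:Trel}
\tr(PY)=0\qquad\text{for all }P\in\T .
\end{equation}
By Lemma~\ref{lem:zero}, $\T$ has an $F$-basis $P_1,\dots,P_t$, with $t\le m^2$, made of polynomial matrices of degree at most $D+m^2q$. Consider the $F$-linear map
\[
\Psi:F^m\longrightarrow\big(M_m(F)/\T\big)^r,\qquad\varphi\longmapsto(v_1\varphi,\dots,v_r\varphi).
\]
We claim that its rank is at most~$r$. Indeed, for $w\in U^\perp$, we have $v_iw\in\R(0)\subset\T(0)$ by~\eqref{eq:crit}, and therefore $v_iwY^{-1}\in\Omega\T$ by~\eqref{eq:span}. After extension of scalars to $\Omega$, the kernel of $\Psi$ thus contains $\Omega U^\perp Y^{-1}$, which has dimension $m-r$. This proves the claim.

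It follows that $\Psi$ vanishes at a non-zero operator $\varphi=b_0+b_1\partial+\dots+b_r\partial^r$. In other words, the homogeneous linear system
\[
v_i\varphi=\sum_{l=1}^tc_{il}P_l\qquad(1\le i\le r)
\]
in the unknowns $b_j$ and $c_{il}$ has a non-zero solution over~$F$. In the matrix of this system, the columns of the $b_j$ are constant, and the $rt$ other columns have degree at most $D+m^2q$. By Cramer's rule, there is a non-zero polynomial solution of degree at most $rt(D+m^2q)\le m^3(D+m^2q)$. For this solution $\varphi\neq0$, because the $P_l$ are independent.

By~\eqref{eq:Trel}, $\varphi(y_{v_i})=\tr(v_i\varphi Y)=0$ for all~$i$. By $(*)$, the order of $\varphi$ is exactly~$r$. The remainder of the right division of $L$ by $\varphi$ has order less than $r$ and annihilates the $y_{v_i}$, so it is zero. Hence $M=b_r^{-1}\varphi$ is as required.

Finally, by Lemma~\ref{lem:zero}, the operators of order at most $r$ that annihilate $y_{v_1},\dots,y_{v_r}$ and have polynomial coefficients of degree at most $m^3(D+m^2q)$ are the solutions of a linear system over $\K'$ of polynomial size. Any non-zero solution, made monic, is~$M$.
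\end{proof}

\subsection{Computing stable subspaces}
In the next lemma, ``stable'' means stable under $\A$, and conjugates are taken over~$\K$.

\begin{lemma}\label{lem:modules}
Let $\A\subset M_m(C)$ be a unital subalgebra given by a basis in $M_m(\K)$. One can compute in polynomial time:
\begin{itemize}
\item[(a)] a chain $0=U_0\subsetneq\dots\subsetneq U_s=C^m$ of stable subspaces defined over $\K$ and, for each $i\geq1$, a stable subspace $U_i'\supset U_{i-1}$ defined over an extension $\K_i/\K$ of degree at most $\dim(U_i/U_{i-1})$, such that $U_i'/U_{i-1}$ is a simple $\A$-module and $U_i$ is the sum of the conjugates of~$U_i'$;
\item[(b)] stable lines, each defined over an extension of degree at most $m$, whose conjugates span the sum of all the stable lines.
\end{itemize}
\end{lemma}

\begin{proof}
By Dickson's criterion, the radical $J$ of $\A$ is the kernel of the form $(x,y)\mapsto\tr(xy)$ on~$\A$. The ideal $J^j$ has a basis made of products of $j$ basis elements of~$J$. Hence the stable subspaces $V_j=\{v:J^jv=0\}$ are defined over $\K$ and computable in polynomial time, and $V_m=C^m$. We treat each non-zero quotient $Z=V_j/V_{j-1}$ separately. The image $\overline\A$ of $\A$ in $\operatorname{End}(Z)$ is semisimple, and we fix a basis of it defined over~$\K$.

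\smallskip

\emph{A splitting element.} We first find a diagonalizable element $a\in\overline\A$, defined over $\K$, whose centralizer in $\overline\A$ is $C[a]$. Write $\nu(x)$ for the number of distinct eigenvalues of~$x$. We maintain an element $x$ whose coordinates are integers between $0$ and $m^2$, starting from $x=0$.

Let $a=\sum\lambda e_\lambda$ be the diagonalizable part of $x$, where the $e_\lambda$ are the spectral projectors. Each $e_\lambda$ is computed over $\K(\lambda)$, and $a$ is obtained by taking traces. The centralizer of $a$ is the semisimple algebra $\mathcal C=\bigoplus e_\lambda\overline\A e_\lambda$. If $\mathcal C=C[a]$, we stop. Otherwise, the trace form is non-degenerate on $\mathcal C$ and on $C[a]$, hence on the orthogonal of $C[a]$ in~$\mathcal C$. Among the elements of a basis of this orthogonal and their pairwise sums, we find $c$ with $\tr(c^2)\neq0$. This element is not nilpotent and has trace zero on each eigenspace of $a$, so it has at least two eigenvalues on one of them. Since $a$ and $c$ commute, $\nu(a+tc)>\nu(a)$ for all but at most $\binom m2$ values of~$t$. We pick such an integer $t$ between $0$ and $m^2$, and set $k=\nu(a+tc)$.

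The Hankel determinant $h(y)=\det\big(\tr y^{i+j}\big)_{0\le i,j<k}$ is a polynomial of degree less than $m^2$ in the coordinates of $y\in\overline\A$. It vanishes if $\nu(y)<k$. If $\nu(y)=k$, it is a positive integer times the square of the Vandermonde determinant of the eigenvalues, so it does not vanish. Starting from $a+tc$, we can therefore replace the coordinates one at a time by integers between $0$ and $m^2$ while keeping $h\neq0$. The result is our new $x$, and $\nu(x)$ has increased. There are at most $m$ rounds. Each of them starts from small coordinates, so it takes polynomial time.

\smallskip

\emph{Simple submodules.} Now $e_\lambda\overline\A e_\lambda=Ce_\lambda$, so that $\overline\A e_\lambda$ is a simple module. If $v\in Z$ is an eigenvector of $a$ for the eigenvalue $\lambda$, then $\overline\A v$ is a non-zero quotient of $\overline\A e_\lambda$, hence is isomorphic to it. For one $\lambda$ in each conjugacy class, compute a basis of the eigenspace over $\K(\lambda)$. For each $v$ in this basis, compute the simple module $S=\overline\A v$ and the sum $\widehat S$ of its conjugates. The latter is spanned by the components of a basis of $S$ along a $\K$-basis of $\K(\lambda)$.

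The spaces $\widehat S$ are defined over $\K$ and their sum is~$Z$. Their partial sums, with repetitions omitted, give the part of the chain $(U_i)$ that lies between $V_{j-1}$ and~$V_j$. When $U_i$ is obtained from $U_{i-1}$ by adding $\widehat S$, we obtain $U_i'$ by adding $S$, and we set $\K_i=\K(\lambda)$. The module $S$ is not contained in the image of $U_{i-1}$ in $Z$, for otherwise $\widehat S$ would be too. Hence $U_i'/U_{i-1}\simeq S$ is simple. Moreover $\lambda$ is an eigenvalue of $a$ on $U_i/U_{i-1}$, which gives the bound on $[\K_i:\K]$. This proves~(a).

A stable line is contained in $V_1$, and then in an eigenspace of~$a$. All the non-zero vectors of this eigenspace generate isomorphic modules, hence stable lines. For (b), it thus suffices to return those modules $S\subset V_1$ that have dimension one.
\end{proof}

\subsection{End of the proof}\label{ssec:end}
We apply Proposition~\ref{prop:algebra} with $3m^2D$ in place of $D$, and then Lemma~\ref{lem:modules} to the resulting algebra~$\A$. We compute the monic right factors $M_i\in\K(z)[\partial]$ and $M_i'\in\K_i(z)[\partial]$ attached to $U_i$ and~$U_i'$. In particular, $M_0=1$ and $M_s=p_m^{-1}L$. Exact divisions then give $L_i$ and $R_i$ with
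\[
M_i=L_iM_{i-1},\qquad M_i'=R_iM_{i-1}.
\]
Each operator is computed directly from its subspace, without recursion, so the total time is polynomial. As $U_i$ is the sum of the conjugates of $U_i'$, the operator $M_i$ is the lclm of the conjugates of~$M_i'$. Cancelling $M_{i-1}$ on the right shows that $L_i$ is the lclm of the conjugates of~$R_i$. We have obtained a decomposition of~$L$.

Under the assumption of (i), the $\A$-module $C^m$ is not simple, by Proposition~\ref{prop:algebra}(a). Hence $U_1'\neq C^m$, and $R_1=M_1'$ is a proper right factor. In the same way, the assertion on first-order factors follows from Lemma~\ref{lem:modules}(b).

We turn to (ii). In both cases, the products $F_i\cdots F_1$ have degree at most $3m^2D$. Indeed, suppose that the $F_i$ have degree at most $D$, and let $g$ be the product of their denominators, so that $\deg(g)\le mD$. By Leibniz's rule, a coefficient of $F_i\cdots F_1$ is a sum of products of derivatives of coefficients of $F_1,\dots,F_i$, one from each operator, with at most $m$ derivations in all. Such a product has a denominator dividing $g^{2m}$, and is $O(z^{mD})$ at infinity. The degree is thus at most $2m^2D+mD\le 3m^2D$.

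By Proposition~\ref{prop:algebra}(a), these products give a chain of stable subspaces of length~$\ell$. The $\A$-module $C^m$ therefore has length at least~$\ell$. Fix $i$, and extend $U_{i-1}\subset U_i'$ to a composition series of this module. By Proposition~\ref{prop:algebra}(b), the series comes from a chain of right factors of $L$ of length at least $\ell$, in which $M_{i-1}$ and $M_i'$ are consecutive. But $\D/\D L$ has length $\ell$, so this chain cannot be refined, by the Jordan--H\"older theorem. This means that $R_i$ is irreducible, and Theorem~\ref{theo:main} is proved.

\section{Proof of Theorem~\ref{theo:rec}}\label{sec:rec}

We replace Taylor expansions at $0$ by sequences of values along an orbit of~$\sigma$. Only the two lemmas of \S\ref{ssec:systems} need new proofs.

\subsection{Choice of an orbit}
Let $c\geq1$ be an integer such that $c\rho$ is an algebraic integer for every root $\rho$ of $p_0p_m$, and also for $\rho=1/\tau$ in the second case. Such an integer is computed in polynomial time by taking norms down to $\Q[z]$ and clearing denominators. Set $z_0=1/(c+1)$, and $z_k=z_0+k$ or $z_k=\tau^kz_0$ for $k\ge0$. These points are distinct. None of them is a root of $p_0p_m$, for otherwise $z_0$ would be integral over $\Z[1/c]$.

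The companion matrix $A$ of $L$ is thus defined and invertible at every~$z_k$, and the same holds for the system of dimension $m^2$ used in \S\ref{ssec:algebra}. For any system $A=B/b$ with $b(z_k)\neq0$ and $B(z_k)$ invertible for all $k$, we set
\[
Y(k)=A(z_{k-1})\cdots A(z_0),\qquad Y(0)=I,\qquad\Delta\varphi=\sigma(\varphi)A .
\]
For the companion matrix, $Y(k)$ is computed in time polynomial in $k$ and $\operatorname{size}(L)$.

Let $\mathcal G$ be the ring of sequences with values in $C$, modulo those that are eventually zero. It contains $F$ through $f\mapsto(f(z_k))_k$, and $\partial$ acts on it by the shift. Solutions of operators are taken in $\mathcal G$, and again $\partial(\varphi Y)=(\Delta\varphi)Y$. We let $\Omega$ be the quotient of $\mathcal G$ by a maximal ideal. It is a field containing $F$, over which $Y$ is invertible. Values of polynomials at $0$ are replaced throughout by values at~$z_0$, and Taylor coefficients by terms of sequences.

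\subsection{The two lemmas}
In Lemma~\ref{lem:fiber}, the identity $b\Delta W=GW$ gives
\[
W(z_{k+1})B(z_k)=G(z_k)W(z_k).
\]
The left-hand side has full row rank, so $G(z_k)$ is invertible. The sequence $u(k)=W(z_k)Y(k)v$ satisfies $b(z_k)u(k+1)=G(z_k)u(k)$. Hence \emph{either all its terms vanish or none does}. This proves the first assertion of the lemma in~$\mathcal G$. The identity~\eqref{eq:span} follows as before after reduction to~$\Omega$.

In Lemma~\ref{lem:zero}, the rows $\varphi_{j+1}=b\Delta\varphi_j=\sigma(\varphi_j)B$ satisfy the same degree bounds, so that~\eqref{eq:detH} holds. If the first $T$ terms of $\varphi Yv$ vanish, then so do the first $T-\rho+1$ terms of $(\det H)u$. By~\eqref{eq:detH}, $\det H$ is non-zero at one of the corresponding points $z_k$. Hence $u(k)=0$, and $u$ is identically zero. Conversely, if $\varphi Yv=0$ in $\mathcal G$, then $\varphi_jYv=0$ in $\mathcal G$ for all $j$, so $u$ is eventually zero, and then identically zero. As $\varphi$ is a polynomial combination of the rows of $W$, all the terms of $\varphi Yv$ vanish.

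\subsection{Conclusion}
The fact $(*)$ holds in $\mathcal G$, because a solution of a recurrence of order $\rho$ is determined by $\rho$ consecutive terms of sufficiently large index. The map $v\mapsto y_v$ is injective because the $Y(k)$ are invertible. The proof of Proposition~\ref{prop:algebra} now applies, with divisions by $z-z_0$ in part~(a). In part~(b), the relations~\eqref{eq:Trel} hold in $\mathcal G$, and the field $\Omega$ only serves to bound the rank of~$\Psi$. Lemma~\ref{lem:modules} does not involve~$\partial$. In \S\ref{ssec:end}, the common denominator $g^{2m}$ is replaced by $g\,\sigma(g)\cdots\sigma^{m-1}(g)$, which has degree at most $m^2D$, and the rest is unchanged. This proves Theorem~\ref{theo:rec}.

\section{Proof of Theorem~\ref{theo:hard}}\label{sec:hard}

In this section, $\partial=\frac{d}{dz}$ again. We reduce from the NP-complete problem \textsc{Exact Cover}~\cite{Karp72}: given distinct non-empty subsets $S_1,\dots,S_n$ of $\{1,\dots,k\}$, decide whether some of them form a partition of $\{1,\dots,k\}$. Set
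\[
a_i=\sum_{j\in S_i}(k+1)^{j-1},\qquad t=\sum_{j=1}^k(k+1)^{j-1}.
\]
The $a_i$ are distinct positive integers. A sum of at most $k$ of them produces no carry in base $k+1$. Hence an exact cover exists if and only if there are integers $e_i\geq0$ with
\begin{equation}\label{eq:knap}
\sum_{i=1}^ne_i\le k\qquad\text{and}\qquad\sum_{i=1}^ne_ia_i=t .
\end{equation}
Equivalently, the $k$-dimensional space
\[
V=\{P\in C[z]:\ \deg(P)\le k,\ P'(0)=tP(0)\}
\]
contains a product $\prod_i(1+a_iz)^{e_i}$.

\subsection{An operator with prescribed right factors}
Let $\Phi_k=\sum_{j=0}^k\frac{(-z)^j}{j!}\partial^j$. By Taylor's formula, $\Phi_k(P)=P(0)$ when $\deg(P)\le k$. Therefore the monic operator
\[
L_0=\partial^{k+1}+\Phi_{k-1}\partial-t\,\Phi_k
\]
annihilates $V$, which is a hyperplane in its space of solutions.

\begin{lemma}\label{lem:L0}
All the solutions of a proper right factor of $L_0$ in $\D$ belong to~$V$.
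\end{lemma}

\begin{proof}
Suppose that $L_0=NM$ with $N$ and $M$ monic of positive order, and that $M$ has a solution outside~$V$. Then $V$ and the solutions of $M$ span the solutions of~$L_0$. Hence the solution space of $N$ is $M(V)$, which consists of rational functions. Let $N_1\in\D$ be the monic operator whose solutions form a hyperplane of $M(V)$. Then $N=(\partial-h'/h)N_1$ for a non-zero rational function~$h$, and the adjoint $L_0^\star$ annihilates $1/h$. As $L_0^\star$ has no finite singularity, $1/h$ is a polynomial.

However, $L_0^\star=(-\partial)^{k+1}-\partial\Phi_{k-1}^\star-t\,\Phi_k^\star$, and $\Phi_k^\star=\sum_{j=0}^k\frac1{j!}\partial^jz^j$ multiplies $z^s$ by $\sum_{j=0}^k\binom{s+j}{j}>0$ for every integer $s\ge0$. Since $t\neq0$, the operator $L_0^\star$ preserves the degree of every non-zero polynomial. This is a contradiction.
\end{proof}

Now let $Q=\prod_{i=1}^n(1+a_iz)$ and
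\[
L=Q^{k+1}\cdot Q^{1/2}L_0\,Q^{-1/2}\in\Q[z][\partial].
\]
Apart from the factor $Q^{k+1}$, this amounts to replacing $\partial$ by $\partial-Q'/(2Q)$ in~$L_0$. The operator $L$ is computed in polynomial time, and $2^{k+1}k!\,L$ has integer coefficients. By Lemma~\ref{lem:L0}, the solution space of a proper right factor of $L$ is $Q^{1/2}U$ for a non-zero subspace $U\subset V$.

We also need the local form of $L$ at a root $c$ of~$Q$. Let $x=z-c$ and $\theta=x\partial$, and let $\mathcal O_c$ be the ring of rational functions without a pole at~$c$. Since $x^j\partial^j=\theta(\theta-1)\cdots(\theta-j+1)$ and $xQ'/(2Q)$ takes the value $1/2$ at $c$, we have $L\in\mathcal O_c[\theta]$ and, for $s\in\Z$,
\begin{equation}\label{eq:ind}
L(x^s)=Q'(c)^{k+1}\prod_{j=0}^k\Big(s-\frac12-j\Big)\,x^s+O(x^{s+1}).
\end{equation}

\subsection{The reduction}
The hardness assertions of Theorem~\ref{theo:hard} follow from the next result.

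\begin{proposition}
The following statements are equivalent.
\begin{enumerate}
\item The conditions~\eqref{eq:knap} have a solution in non-negative integers.
\item $L$ has a proper monic right factor in $\D$ of degree at most~$n$.
\item $L$ is a product of two non-constant elements of $\Q[z][\partial]$.
\item $L$ is a product of two non-constant elements of $C[z][\partial]$.
\item $L$ has a proper monic right factor in $\D$ all of whose finite singularities are roots of~$Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (1), and let $P=\prod_i(1+a_iz)^{e_i}\in V$. The annihilator of $Q^{1/2}P$,
\[
M=\partial-\sum_{i=1}^n\Big(e_i+\frac12\Big)\frac{a_i}{1+a_iz},
\]
is a right factor of $L$ of degree $n$, which gives~(2). Write $L=N\cdot QM$, where $QM\in\Q[z][\partial]$ and $N\in\Q(z)[\partial]$. The coefficients of $N$ can have poles only at the roots $c$ of~$Q$. At such a point, $QM=\varepsilon(\theta-f)$ with $f\in\mathcal O_c$ and $\varepsilon$ a unit of~$\mathcal O_c$. The division of $L$ by $\theta-f$ takes place in $\mathcal O_c[\theta]$, so $N$ has no pole at~$c$. Hence $N\in\Q[z][\partial]$, which gives~(3), and (3) implies~(4).

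Assume (2). The solutions of the factor are ramified at each of the $n$ roots of $Q$, so its denominator vanishes there. As this denominator has degree at most $n$, it has no other root. This gives~(5).

Assume (4), with $L=NM$. The leading coefficients of $N$ and $M$ divide $Q^{k+1}$. If $M$ had order $0$, it would be a polynomial vanishing at some root $c$ of $Q$, and $L(x^{-1})$ would have no pole at~$c$. If $N$ had order $0$, then $L(1)$ would vanish at some root of~$Q$. Both conclusions contradict~\eqref{eq:ind}. So $M$, made monic, satisfies~(5).

Finally, assume (5). Let $r$ be the order of the factor and $Q^{1/2}U$ its solution space. The origin is an ordinary point of the factor, so the valuations at $0$ of the non-zero elements of $U$ are $0,1,\dots,r-1$. But no element of $V$ has valuation~$1$. Hence $r=1$, and $U$ is spanned by some $P\in V$ with $P(0)=1$. Every root of $P$ is a singularity of the factor, hence a root of~$Q$. Thus $P=\prod_i(1+a_iz)^{e_i}$, which gives~(1).
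\end{proof}

\subsection{Membership in NP}
Let $L\in\Z[z][\partial]$ have total degree $d\geq1$ in $z$ and $\partial$, and suppose that $L=NM$ in $\Q[z][\partial]$. It remains to show that $N$ and $M$ can be chosen of polynomial size. Their total degrees add up to~$d$. Since $\mathbb F_p[z][\partial]$ is a domain for every prime $p$, Gauss's lemma holds, and we may assume that $N$ and $M$ have integer coefficients.

Identify $X=\sum x_{ij}z^i\partial^j$ with the commutative polynomial $\sum x_{ij}z^i\xi^j$, and denote the commutative product by~$\odot$. Then
\begin{equation}\label{eq:star}
L=\sum_{l\ge0}\frac1{l!}\,\frac{\partial^lN}{\partial\xi^l}\odot\frac{\partial^lM}{\partial z^l}.
\end{equation}
Set $\lambda=2^{d+1}d$ and $\|X\|=\sum|x_{ij}|\lambda^{i+j}$. This norm is submultiplicative for $\odot$. In total degree at most $d$, a partial derivative multiplies it by at most $d/\lambda$. Hence the terms of~\eqref{eq:star} with $l\geq1$ have total norm at most
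\[
\big(e^{d^2/\lambda^2}-1\big)\|N\|\,\|M\|\le\tfrac12\,4^{-d}\,\|N\|\,\|M\| .
\]
On the other hand, let $\mu(X)$ be the Mahler measure of $X(\lambda z,\lambda\xi)$. It is multiplicative for $\odot$, and $\mu(X)\le\|X\|\le4^{\deg(X)}\mu(X)$ by~\cite{Mahler62}. Therefore $\|N\odot M\|\ge4^{-d}\|N\|\,\|M\|$, and~\eqref{eq:star} yields
\[
\|N\|\,\|M\|\le2\cdot4^d\,\|L\| .
\]
Both norms on the left are at least~$1$. If the coefficients of $L$ are bounded by $H$, those of $N$ and $M$ thus have $O(d^2+\log H)$ bits. The pair $(N,M)$ is a certificate of polynomial size, and Theorem~\ref{theo:hard} is proved.

\end{document}
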